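\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\arabic*.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Mb}{\overline{M}}
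\newcommand{\Ob}{\overline{\mathcal{O}}}

\title[Heights of plane models of modular curves]{Plane models of modular curves have height at least linear in the index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known plane equations of modular curves have very large coefficients, and much work has gone into finding coordinates that make them smaller. We show that there is a limit to this search: every plane model of a modular curve of positive genus and index~$D$, of any degree and over any number field, has normalized height at least $cD$ for an explicit constant $c>0$. It follows that the smallest possible height has order exactly $N^2$ for $X_1(N)$ and $N^3$ for $X(N)$. These results come from a general inequality, which bounds the height of a plane curve from below by the area of its Newton polygon divided by its Euler characteristic, and which is optimal up to a constant factor.
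\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a congruence subgroup of $\SL_2(\Z)$, and let $X_\Gamma$ be the associated modular curve over~$\Qbar$. To compute with $X_\Gamma$, one usually picks two modular functions $x,y$ that generate its function field, and works with the irreducible polynomial $F\in\Qbar[x,y]$ relating them. We call such an $F$ a \emph{plane model} of~$X_\Gamma$. The classical modular polynomial $\Phi_N$ is a plane model of $X_0(N)$, and plane models of $X_1(N)$ are a standard tool for producing elliptic curves with prescribed torsion~\cite{Rei86,Sut12}.

These polynomials quickly become unwieldy. By a theorem of Cohen~\cite{Coh84}, the logarithm of the largest coefficient of $\Phi_N$ is asymptotic to $6\psi(N)\log N$, where $\psi(N)$ is the index of $\Gamma_0(N)$. The equations of $X_1(N)$ obtained from division polynomials also have rapidly growing coefficients.

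A better choice of $x$ and $y$ can help considerably. For $X_1(N)$, smaller equations have been found using modular units~\cite{Yan06} and by a computer search through birational transformations~\cite{Sut12}. For modular polynomials of prime level~$\ell$, replacing $j$ by a suitable invariant on a genus~$0$ cover of degree~$d$ divides the height by~$d$ asymptotically, as shown by A.~Zhang~\cite{Zha26} for $j^{1/3}$ and the Weber function, with a general upper bound due to Ehrlich and Kieffer~\cite{EK26}.

How far can such improvements go? For class polynomials, Br\"oker and Stevenhagen~\cite{BS08} showed that no modular function gains more than a bounded factor. For the equations of the curves themselves, we know of no lower bound that tends to infinity with the level. The difficulty is that $x$ and $y$ may depend on $\Gamma$ in an arbitrary way and have arbitrarily large degree. The general estimates for curves in a torus, due to Amoroso and David~\cite{AD00,AD03}, bound the height from below by a negative power of $\log\deg F$. Our goal in this paper is to prove a lower bound that holds for all plane models and has the correct order of magnitude.

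\subsection*{Main results}

We measure the size of $F$ by its normalized height $\hh(F)$, whose definition is recalled in \S\ref{subsec:heights}. If $F=\sum a_{ij}x^iy^j$ has coprime integer coefficients, then $\hh(F)$ is its logarithmic Mahler measure, so that $\hh(F)\leq\frac12\log\sum a_{ij}^2$. Let $D_\Gamma$ be the index of the image of $\Gamma$ in $\PSL_2(\Z)$.

\begin{theorem}\label{thm:main-lower}
Let $\Gamma$ be a congruence subgroup such that $X_\Gamma$ has positive genus. Then every plane model $F\in\Qbar[x,y]$ of $X_\Gamma$ satisfies
\[
\hh(F)\geq \frac{D_\Gamma}{2\,020\,000}.
\]
\end{theorem}

Thus the sum of the squares of the coefficients of any integral plane model is exponentially large in~$D_\Gamma$. We have made no attempt to optimize the constant, but the order of growth cannot be improved.

\begin{theorem}\label{thm:main-sharp}
Let $N\geq 13$, and let $\Gamma$ be $\Gamma_1(N)$ or $\Gamma(N)$. Then $X_\Gamma$ has a plane model of total degree at most $D_\Gamma$ and height $O(D_\Gamma)$. Consequently,
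\[
\inf_{F\text{ model of }X_1(N)}\hh(F)\asymp N^2
\qquad\text{and}\qquad
\inf_{F\text{ model of }X(N)}\hh(F)\asymp N^3,
\]
with absolute implied constants.
\end{theorem}

For $X_0(N)$, our result falls short of a complete answer: a factor $\log N$ remains between Theorem~\ref{thm:main-lower} and the height of~$\Phi_N$.

Theorem~\ref{thm:main-lower} is a consequence of an inequality valid for arbitrary curves.

\begin{theorem}\label{thm:main-general}
Let $F\in\Qbar[x,y]$ be irreducible, and assume that its Newton polygon $\Delta$ has nonempty interior. Let $X$ be the smooth projective model of the curve $F=0$, let $g$ be its genus, let $S\subset X(\Qbar)$ be the set of zeros and poles of $x$ and~$y$, and put $\chi=2g-2+\#S$. Then
\[
\hh(F)\geq\frac{\area(\Delta)}{320\,\chi}.
\]
\end{theorem}

A generic polynomial with Newton polygon $\Delta$ has $\chi=2\area(\Delta)$. The theorem says that a plane curve whose Euler characteristic is much smaller than this, for instance because it is very singular, must have large height. A curve of large gonality has only very singular plane models, and we obtain the following bound.

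\begin{corollary}\label{cor:main-gonality}
Let $X$ be a curve over $\Qbar$ of genus $g\geq1$ and gonality~$\gamma$. Then every plane model $F$ of $X$ satisfies
\[
\hh(F)\geq\frac{\gamma^2}{1920\,(g-1+2\gamma)}.
\]
\end{corollary}

Let us outline the proof of Theorem~\ref{thm:main-general}. Each monomial in $x,y$ defines a probability measure on $X(\C)$, namely the limit distribution of the points where it is a root of unity. By the arithmetic Hodge index theorem, these measures are all close to each other in the energy norm when $\hh(F)$ is small. This step is a quantitative form of the equidistribution approach to the Bogomolov conjecture, as in~\cite{SUZ97,Bil97,FRL06}. To tell the measures apart, we need a test function of small energy. We obtain one by pulling back coordinate functions from the sphere, a device used by Yang and Yau~\cite{YY80} to bound eigenvalues of the Laplacian. The map to the sphere is the logarithmic Gauss map~\cite{Kap91,Mik00}, whose degree is at most~$\chi$. The main point is to show that this test function always detects a difference of definite size.

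\subsection*{Organization of the paper}
In \S\ref{sec:background}, we collect the facts we need on heights and arithmetic intersection numbers. We attach measures to monomials and compare them in \S\ref{sec:measures}, and we prove Theorem~\ref{thm:main-general} in \S\ref{sec:general}. Corollary~\ref{cor:main-gonality} and Theorems~\ref{thm:main-lower} and~\ref{thm:main-sharp} are deduced in \S\ref{sec:modular}. We end with examples in \S\ref{sec:examples}.

\subsection*{Notation}
For $u=(a,b)\in\Z^2$, we write $z^u=x^ay^b$, and we put $\Log=(\log|x|,\log|y|)$, so that $\log|z^u|=u\cdot\Log$. The symbols $\ll$, $\asymp$ and $O$ involve absolute constants unless stated otherwise.

On a Riemann surface, we normalize $d^c$ so that $dd^c\log|t|$ is the Dirac mass at $t=0$. In a local coordinate with area form~$dA$, this means that
\[
dd^c\varphi=\frac{1}{2\pi}\nabla^2\varphi\,dA
\qquad\text{and}\qquad
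d\varphi_1\wedge d^c\varphi_2=\frac{1}{2\pi}\nabla\varphi_1\cdot\nabla\varphi_2\,dA.
\]
The \emph{energy} of a locally Lipschitz, complex-valued function is $\En(\varphi)=\int d\varphi\wedge d^c\overline\varphi$; more precisely, it is the sum of the energies of its real and imaginary parts.

If $X$ is a curve over a number field~$K$, then $X(\C)$ denotes the disjoint union of the Riemann surfaces $X_\sigma(\C)$ over all embeddings $\sigma:K\to\C$. \emph{All integrals, masses and energies on $X(\C)$ are divided by $[K:\Q]$.} In other words, they are averages over the embeddings.

\section{Background on heights and plane curves}\label{sec:background}

In this section, we fix our conventions and recall the results from Arakelov geometry that will be used in \S\ref{sec:measures}.

\subsection{Heights of polynomials}\label{subsec:heights}
Let $K$ be a number field, and let $F$ be a nonzero Laurent polynomial in $x,y$ over~$K$. For a place $v$ of~$K$, let $|F|_v$ be the largest absolute value of a coefficient of~$F$, and let $n_v=[K_v:\Q_v]/[K:\Q]$. The usual height of $F$ is $h(F)=\sum_v n_v\log\max(1,|F|_v)$. Its \emph{normalized height} is
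\[
\hh(F)=\frac{1}{[K:\Q]}\sum_{\sigma:K\to\C}m(\sigma F)+\sum_{v\text{ finite}}n_v\log|F|_v,
\]
where $m(G)$ is the mean value of $\log|G|$ on the torus $|x|=|y|=1$.

The normalized height is additive on products and vanishes on constants and monomials. It does not change when $x,y$ are multiplied by roots of unity, or replaced by two multiplicatively independent monomials. If $F$ has $t$ nonzero coefficients, then Jensen's inequality gives
\begin{equation}\label{eq:compare-heights}
\hh(F)\leq h(F)+\tfrac12\log t.
\end{equation}

\subsection{Newton polygons}\label{subsec:newton}
From now until the end of \S\ref{sec:general}, we keep the notation and assumptions of Theorem~\ref{thm:main-general}, and we fix a number field $K$ containing the coefficients of~$F$. For $Q\in S$, let
\[
\nu_Q=(\ord_Qx,\ord_Qy)\in\Z^2\setminus\{0\}.
\]
For $u\in\R^2$, we have
\begin{equation}\label{eq:degree}
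d(u):=\frac12\sum_{Q\in S}|u\cdot\nu_Q|=\max_{p,p'\in\Delta}\det(u,p-p').
\end{equation}
Indeed, both sides equal the degree of $z^u$ on $X$ when $u\in\Z^2$: this is clear for $u=(1,0)$, and follows for primitive $u$ by a monomial change of variables. The general case follows by homogeneity and continuity. Since $\Delta$ has nonempty interior, $d$ is a norm on $\R^2$ and the vectors $\nu_Q$ span~$\R^2$.

The differentials $dx/x$ and $dy/y$ are sections of $\Omega^1_X(S)$, a line bundle of degree~$\chi$. Their residues at $Q$ are the entries of $\nu_Q$, so they are linearly independent. In particular, $\chi\geq1$.

\subsection{Arithmetic intersection numbers}\label{subsec:intersection}
We use the symmetric bilinear intersection pairing on integrable adelic line bundles on~$X$ from~\cite{Zha95}, divided by $[K:\Q]$. Let $\Ob(1)$ denote $\mathcal O(1)$ on $\Proj^1$ with its canonical metrics. It is semipositive, it defines the Weil height, its curvature at archimedean places is the Haar probability measure on the unit circle, and $\Ob(1)^2=0$. We need three standard facts.

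\begin{enumerate}
\item \emph{The integration formula} \cite{CLT09}. If $\Lb$ is semipositive and $e$ is a nonzero rational section of~$M$, then
\begin{equation}\label{eq:integration}
\Lb\cdot\Mb=h_{\Lb}(\dv e)-\sum_v n_v\int\log\|e\|_v\,c_1(\Lb)_v,
\end{equation}
where each $c_1(\Lb)_v$ is a positive measure on the $v$-adic analytification of~$X$.
\item \emph{Heights of plane curves} \cite{Mai00,CLT09}. Let $\overline H_1,\overline H_2$ be the two pullbacks of $\Ob(1)$ to $\Proj^1\times\Proj^1$. Their intersection number on the closure of the divisor $G=0$ of $\Gm^2$ is $\hh(G)$.
\item \emph{The arithmetic Hodge index theorem} (Faltings and Hriljac; see \cite{YZ17} for the adelic version). If $\deg M=0$, then $\Mb^2\leq0$.
\end{enumerate}

For $u\in\Z^2\setminus\{0\}$, let $\Lb_u$ be the pullback of $\Ob(1)$ under $z^u:X\to\Proj^1$. It has degree~$d(u)$.

\begin{lemma}\label{lem:intersection}
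For nonzero $u,u'\in\Z^2$, we have $\Lb_u\cdot\Lb_{u'}=|\det(u,u')|\,\hh(F)$.
\end{lemma}
\begin{proof}
If $u$ and $u'$ are proportional, then both bundles are multiples of the pullback of $\Ob(1)$ under the same map, and the product is zero. Otherwise, $(z^u,z^{u'})$ is an isogeny of $\Gm^2$, whose kernel $C$ has order $|\det(u,u')|$. The direct image of the divisor $F=0$ is the divisor of the Laurent polynomial $G$ defined by
\[
G(z^u,z^{u'})=\prod_{(\zeta_1,\zeta_2)\in C}F(\zeta_1x,\zeta_2y).
\]
As $X$ is birational to the curve $F=0$, the projection formula and the second fact above give $\Lb_u\cdot\Lb_{u'}=\hh(G)=\#C\cdot\hh(F)$.
\end{proof}

\section{Monomials and measures}\label{sec:measures}

In this section, we turn Lemma~\ref{lem:intersection} into two inequalities on~$X(\C)$. They are the only arithmetic input in the proof of Theorem~\ref{thm:main-general}.

\subsection{Construction of the measures}
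Let $u\in\R^2\setminus\{0\}$. The function $u\cdot\Log$ is harmonic away from~$S$. Near $Q\in S$, it differs from $(u\cdot\nu_Q)\log|t|$ by a harmonic function, where $t$ is a local parameter. Hence the equality of currents
\begin{equation}\label{eq:def-mu}
2d(u)\,\mu_u=dd^c|u\cdot\Log|+\sum_{Q\in S}|u\cdot\nu_Q|\,\delta_Q
\end{equation}
defines a positive measure $\mu_u$ without atoms on each $X_\sigma(\C)$. It has mass~$1$ by~\eqref{eq:degree}. We see from~\eqref{eq:def-mu} that $\mu_u$ only depends on the line $\R u$, and varies continuously with $u$ in the weak topology. When $u\in\Z^2$, the measure $d(u)\mu_u$ is the pullback of the Haar measure under~$z^u$, that is, the curvature of~$\Lb_u$.

\subsection{Comparison of the measures}
By a \emph{test function}, we mean a smooth function $\varphi:X(\C)\to\C$ that takes the same value at complex conjugate points.

\begin{proposition}\label{prop:compare}
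Let $u,u'\in\R^2\setminus\{0\}$, and let $\varphi$ be a test function. Then
\begin{align}
d(u)\int|u'\cdot\Log|\,\mu_u&\leq2\,|\det(u,u')|\,\hh(F),\label{eq:moment}\\
d(u)d(u')\left|\int\varphi\,(\mu_u-\mu_{u'})\right|^2&\leq2\,|\det(u,u')|\,\hh(F)\,\En(\varphi).\label{eq:energy}
\end{align}
\end{proposition}
\begin{proof}
Suppose first that $u,u'\in\Z^2$. We apply~\eqref{eq:integration} to $\Lb_u$ and to the section $e$ of $L_{u'}$ whose divisor is the polar divisor of~$z^{u'}$. It satisfies $-\log\|e\|_v=\log^+|z^{u'}|_v$ at every place. All terms on the right of~\eqref{eq:integration} are then nonnegative. Keeping only the archimedean integrals, we get from Lemma~\ref{lem:intersection}
\[
d(u)\int\log^+|z^{u'}|\,\mu_u\leq|\det(u,u')|\,\hh(F).
\]
Adding the same inequality for $-u'$ gives~\eqref{eq:moment}.

To prove~\eqref{eq:energy}, we may treat the real and imaginary parts of $\varphi$ separately, so assume that $\varphi$ is real. Let $\Ob_\varphi$ be the trivial bundle, with $\|1\|=e^{-\varphi}$ at archimedean places and the trivial metric elsewhere. Put $\Mb=d(u')\Lb_u-d(u)\Lb_{u'}$. Both bundles have degree~$0$, and
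\begin{gather*}
\Mb^2=-2d(u)d(u')|\det(u,u')|\,\hh(F),\qquad \Ob_\varphi^2=-\En(\varphi),\\
\Mb\cdot\Ob_\varphi=d(u)d(u')\int\varphi\,(\mu_u-\mu_{u'}).
\end{gather*}
By the Hodge index theorem, the pairing is negative semidefinite on their span. The Cauchy--Schwarz inequality for this pairing is~\eqref{eq:energy}.

Both inequalities extend to rational vectors by homogeneity, and~\eqref{eq:energy} extends to real vectors by continuity. So does~\eqref{eq:moment} after multiplying the integrand by a continuous function $0\leq\eta\leq1$ that vanishes near~$S$. We conclude by letting $\eta$ increase to~$1$.
\end{proof}

\section{Heights of plane curves}\label{sec:general}

In this section, we prove Theorem~\ref{thm:main-general}. After choosing coordinates in \S\ref{subsec:coordinates}, we introduce a test function $\xi$ in \S\ref{subsec:gauss} and an auxiliary function $f$ in \S\ref{subsec:auxiliary}. We then bound the integral of $\overline\xi\,dd^cf$ from below and from above. Throughout, we work on the open surface $U=X(\C)\setminus S$.

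\subsection{Choice of coordinates}\label{subsec:coordinates}
Given a basis $(e_1,e_2)$ of $\R^2$ of determinant~$1$, we write
\[
u_\alpha=(\cos\alpha)e_1+(\sin\alpha)e_2,\qquad d_\alpha=d(u_\alpha),\qquad\mu_\alpha=\mu_{u_\alpha},\qquad P=\int_0^\pi d_\alpha\,d\alpha.
\]
Note that $\det(u_\alpha,u_{\alpha'})=\sin(\alpha'-\alpha)$. We will use the elementary integrals
\begin{equation}\label{eq:integrals}
\int_0^\pi|\cos(\alpha-\theta)|\,d\alpha=2,\qquad
\int_0^\pi e^{2i\alpha}|\cos(\alpha-\theta)|\,d\alpha=\frac23e^{2i\theta}.
\end{equation}
The first one shows that the integral of $|\sin(\alpha'-\alpha)|$ over $[0,\pi]^2$ is~$2\pi$.

The following lemma puts $\Delta$ in the position of minimal perimeter, as in~\cite{Pet61}.

\begin{lemma}\label{lem:position}
For every basis of determinant~$1$, we have $P^2\geq4\pi\area(\Delta)$. Moreover, the basis can be chosen so that
\begin{equation}\label{eq:balanced}
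\int_0^\pi e^{2i\alpha}d_\alpha\,d\alpha=0.
\end{equation}
\end{lemma}
\begin{proof}
Give $\R^2$ the Euclidean structure for which $(e_1,e_2)$ is orthonormal; this does not change areas. By~\eqref{eq:degree}, $d_\alpha$ is the width of $\Delta$ in the direction orthogonal to~$u_\alpha$. By Cauchy's formula, $P$ is the perimeter of~$\Delta$, and the first claim is the isoperimetric inequality.

Write $e_1\cdot\nu_Q+i\,e_2\cdot\nu_Q=r_Qe^{i\theta_Q}$, where the dot still denotes the standard pairing. By~\eqref{eq:degree} and~\eqref{eq:integrals},
\[
P=\sum_{Q\in S}r_Q\qquad\text{and}\qquad\int_0^\pi e^{2i\alpha}d_\alpha\,d\alpha=\frac13\sum_{Q\in S}r_Qe^{2i\theta_Q}.
\]
Since the $\nu_Q$ span $\R^2$, the function $P$ of $(e_1,e_2)\in\SL_2(\R)$ is proper and attains its minimum. If we change the basis by $\exp\bigl(t\left(\begin{smallmatrix}a&b\\b&-a\end{smallmatrix}\right)\bigr)$, the derivative of $r_Q$ at $t=0$ is $r_Q(a\cos2\theta_Q+b\sin2\theta_Q)$. At the minimum, these derivatives sum to zero for all $a,b$, which gives~\eqref{eq:balanced}.
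\end{proof}

We fix such a basis, and define a proper map $w=(w_1,w_2):U\to\R^2$ with polar coordinates $r,\theta$ by
\[
w_k=e_k\cdot\Log,\qquad w_1+iw_2=re^{i\theta}.
\]
Since $r^2$ is real analytic and nonconstant on each component of~$U$, the level sets of $r$ have Lebesgue measure zero. We have $u_\alpha\cdot\Log=r\cos(\alpha-\theta)$. Hence \eqref{eq:integrals} and~\eqref{eq:def-mu} give the following equalities of finite measures on~$U$:
\begin{equation}\label{eq:averages}
dd^cr=\int_0^\pi d_\alpha\,\mu_\alpha\,d\alpha,\qquad
dd^c(re^{2i\theta})=3\int_0^\pi e^{2i\alpha}d_\alpha\,\mu_\alpha\,d\alpha.
\end{equation}
In particular, $dd^cr$ is positive and has mass~$P$.

\subsection{The logarithmic Gauss map}\label{subsec:gauss}
Let $\omega_k=e_k\cdot(dx/x,dy/y)$, so that $dw_k=\re\omega_k$. Writing $\omega_k=a_k\,dt$ in a local coordinate, we put
\[
\rho=\frac{1}{2\pi}\bigl(|a_1|^2+|a_2|^2\bigr)\,dA
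\qquad\text{and}\qquad
B=\left(\frac{\re(a_k\overline{a_l})}{|a_1|^2+|a_2|^2}\right)_{1\leq k,l\leq2}.
\]
Neither depends on the coordinate. The matrix $B$ is real, symmetric, positive semidefinite and of trace~$1$, and $dw_k\wedge d^cw_l=B_{kl}\,\rho$. As $w_1,w_2$ are harmonic, the chain rule gives
\begin{equation}\label{eq:chain}
dd^c(G\circ w)=\tr(B\Hess G)\,\rho,\qquad
d(G\circ w)\wedge d^c(\overline G\circ w)=(\nabla G)^tB\,\nabla\overline G\,\rho
\end{equation}
wherever $G:\R^2\to\C$ is smooth. Our test function is
\[
\xi=B_{11}-B_{22}+2iB_{12}.
\]

\begin{lemma}\label{lem:xi}
The function $\xi$ extends to a test function on $X(\C)$, with $|\xi|\leq1$ and $\En(\xi)\leq\frac83\chi$.
\end{lemma}
\begin{proof}
Let $s=\omega_2/\omega_1$ be the logarithmic Gauss map. By \S\ref{subsec:newton}, it is a meromorphic function of degree at most $\chi$ on each $X_\sigma(\C)$, and it commutes with complex conjugation. We have
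\[
\xi=\frac{1-|s|^2}{1+|s|^2}+i\,\frac{2\re s}{1+|s|^2}.
\]
Under stereographic projection, the real and imaginary parts of $\xi$ are the pullbacks by $s$ of two coordinate functions on the unit sphere. Each coordinate function has energy $\frac{1}{2\pi}\cdot\frac{8\pi}{3}=\frac43$, and pulling back by a holomorphic map multiplies the energy by the degree.
\end{proof}

Where $r>0$, we write the matrix of $B$ in the orthonormal frame $(\partial_r,r^{-1}\partial_\theta)$ as $\left(\begin{smallmatrix}1-\kappa&\beta\\ \beta&\kappa\end{smallmatrix}\right)$. Then $0\leq\kappa\leq1$, $|\beta|\leq\frac12$, and
\begin{equation}\label{eq:xi-polar}
\xi=e^{2i\theta}(1-2\kappa+2i\beta).
\end{equation}
The function $\kappa$ measures how far the differential of $w$ is from being radial. The next lemma shows that it is controlled by the height.

\begin{lemma}\label{lem:angular}
The integral $J=\int_{r>0}\kappa\rho$ satisfies $J\leq2\pi\,\hh(F)$.
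\end{lemma}
\begin{proof}
Where $r>0$, we have $dd^cr=\kappa\rho/r$ by~\eqref{eq:chain}, so $J=\int_Ur\,dd^cr$. Using \eqref{eq:integrals}, \eqref{eq:averages} and then~\eqref{eq:moment}, we find
\[
J=\frac12\int_0^\pi\!\!\int_0^\pi\left(d_\alpha\int|u_{\alpha'}\cdot\Log|\,\mu_\alpha\right)d\alpha\,d\alpha'\leq2\pi\,\hh(F).\qedhere
\]
\end{proof}

\subsection{The auxiliary function}\label{subsec:auxiliary}
For a parameter $\delta>0$, define
\[
\phi(r)=\begin{cases}r^2/(2\delta)&\text{if }r\leq\delta,\\ r-\delta/2&\text{if }r\geq\delta,\end{cases}
\qquad\qquad f=\phi(r)e^{2i\theta}.
\]
For $r\leq\delta$, we have $f=(w_1+iw_2)^2/(2\delta)$. Thus $\phi(r)$ and $f$ are $C^1$ functions on $U$ with locally Lipschitz derivatives. The currents $dd^c\phi(r)$ and $dd^cf$ therefore have locally bounded densities, which are given almost everywhere by~\eqref{eq:chain}.

We split $J=J_0+J_1$, where $J_0$ is the integral over $0<r<\delta$ and $J_1$ the integral over $r>\delta$.

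\begin{lemma}\label{lem:area}
For every $\delta>0$, we have $\delta P-J_1\leq\rho(\{r<\delta\})\leq\delta P$.
\end{lemma}
\begin{proof}
The function $\phi(r)-r+\delta/2$ has compact support in~$U$, so $dd^c\phi(r)$ has the same mass as $dd^cr$, namely~$P$. By~\eqref{eq:chain}, it equals $\rho/\delta$ where $r<\delta$, and $\kappa\rho/r$ where $r>\delta$. The mass of the second part lies between $0$ and $J_1/\delta$.
\end{proof}

\begin{proposition}\label{prop:lower}
The measure $dd^cf$ is finite on~$U$, and
\[
\re\int_U\overline\xi\,dd^cf\geq P-\frac{4J}{\delta}.
\]
\end{proposition}
\begin{proof}
Where $r<\delta$, formula~\eqref{eq:chain} gives $dd^cf=\xi\rho/\delta$. By~\eqref{eq:xi-polar},
\[
\overline\xi\,dd^cf=\frac{|\xi|^2}{\delta}\rho\geq\frac{(1-2\kappa)^2}{\delta}\rho\geq\frac{1-4\kappa}{\delta}\rho.
\]
Where $r>\delta$, the Hessian of $(r-\delta/2)e^{2i\theta}$ in the polar frame is
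\[
\frac{e^{2i\theta}}{r^2}\begin{pmatrix}0&i\delta\\ i\delta&2\delta-3r\end{pmatrix},
\qquad\text{so}\qquad
dd^cf=\frac{e^{2i\theta}}{r^2}\bigl(2i\beta\delta-\kappa(3r-2\delta)\bigr)\rho.
\]
This is a finite measure: $\kappa\rho$ is finite by Lemma~\ref{lem:angular}, and $\rho/r^2$ is finite on $\{r>\delta\}$ because $\rho(\{r<t\})\leq tP$ for all $t>0$. Multiplying by the conjugate of~\eqref{eq:xi-polar}, we obtain
\[
\re\bigl(\overline\xi\,dd^cf\bigr)=\frac{4\beta^2\delta-\kappa(1-2\kappa)(3r-2\delta)}{r^2}\,\rho\geq-\frac{3\kappa}{\delta}\rho.
\]
Adding the two regions and using Lemma~\ref{lem:area} gives
\[
\re\int_U\overline\xi\,dd^cf\geq\frac{\rho(\{r<\delta\})-4J_0-3J_1}{\delta}\geq P-\frac{4J}{\delta}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
We have
\[
\left|\int_U\overline\xi\,dd^cf\right|\leq\sqrt{\En(\xi)}\left(6\sqrt{\pi\,\hh(F)}+\sqrt{\delta P+4J}\right).
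\]
\end{proposition}
\begin{proof}
Write $f=f_0+f_1$, where $f_0=re^{2i\theta}$ and $f_1=(\phi(r)-r)e^{2i\theta}$. We treat the two terms separately.

\subsubsection*{The term $f_0$}
By~\eqref{eq:averages}, \eqref{eq:balanced} and the definition of~$P$,
\[
\int_U\overline\xi\,dd^cf_0=\frac3P\int_0^\pi\!\!\int_0^\pi e^{2i\alpha}d_\alpha d_{\alpha'}\left(\int\overline\xi\,(\mu_\alpha-\mu_{\alpha'})\right)d\alpha\,d\alpha'.
\]
We apply the Cauchy--Schwarz inequality for the measure $d_\alpha d_{\alpha'}\,d\alpha\,d\alpha'$, which has mass~$P^2$, and then~\eqref{eq:energy}. This yields
\[
\left|\int_U\overline\xi\,dd^cf_0\right|^2\leq9\int_0^\pi\!\!\int_0^\pi2\,|\sin(\alpha'-\alpha)|\,\hh(F)\,\En(\xi)\,d\alpha\,d\alpha'=36\pi\,\hh(F)\,\En(\xi).
\]

\subsubsection*{The term $f_1$}
The function $f_1$ is locally Lipschitz, and $dd^cf_1=dd^cf-dd^cf_0$ is a finite measure. As a function of~$w$, its gradient in the polar frame is $e^{2i\theta}\bigl(\phi'(r)-1,\ 2i(\phi(r)/r-1)\bigr)$. Since $B$ is real, the cross terms in~\eqref{eq:chain} cancel, and
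\begin{align*}
\En(f_1)&=\int_U\Bigl((1-\kappa)(1-\phi'(r))^2+4\kappa\bigl(1-\phi(r)/r\bigr)^2\Bigr)\rho\\
&\leq\rho(\{r<\delta\})+4J\leq\delta P+4J.
\end{align*}
Choose a smooth function $\eta:\R_{\geq0}\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $R>0$, the function $\eta_R=\eta(r/R)$ is smooth with compact support in~$U$, and $\En(\eta_R)\leq2P\sup|\eta'|^2/R$ by Lemma~\ref{lem:area}. Integrating by parts and using $|\xi|\leq1$, we get
\[
\left|\int_U\eta_R\,\overline\xi\,dd^cf_1\right|=\left|\int_Ud(\eta_R\overline\xi)\wedge d^cf_1\right|\leq\left(\sqrt{\En(\xi)}+\sqrt{\En(\eta_R)}\right)\sqrt{\En(f_1)}.
\]
Letting $R\to\infty$ bounds the contribution of $f_1$ by $\sqrt{\En(\xi)(\delta P+4J)}$.
\end{proof}

\subsection{The height bound}
It remains to compare the two estimates.

\begin{theorem}[= Theorem~\ref{thm:main-general}]
We have $\area(\Delta)\leq320\,\chi\,\hh(F)$.
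\end{theorem}
\begin{proof}
Let $H>\hh(F)$. Then $H>0$ by Lemma~\ref{lem:angular}, and we take $\delta=16\pi H/P$. The same lemma gives $4J/\delta\leq P/2$ and $\delta P+4J\leq24\pi H$. By Propositions~\ref{prop:lower} and~\ref{prop:upper} and Lemma~\ref{lem:xi},
\[
\frac P2\leq\bigl(6+\sqrt{24}\bigr)\sqrt{\tfrac83\pi\chi H}.
\]
Together with Lemma~\ref{lem:position}, this implies
\[
\area(\Delta)\leq\frac{P^2}{4\pi}\leq\frac83\bigl(6+\sqrt{24}\bigr)^2\chi H\leq320\,\chi H.
\]
We conclude by letting $H$ decrease to $\hh(F)$.
\end{proof}

\section{Heights of modular curves}\label{sec:modular}

In this section, we deduce the lower bound for modular curves from their large gonality, and we construct models of $X_1(N)$ and $X(N)$ that attain it up to a constant.

\subsection{Lower bounds from gonality}

\begin{lemma}\label{lem:minima}
In the setting of Theorem~\ref{thm:main-general}, let $d_1\leq d_2$ be the successive minima of the norm $d$ on~$\Z^2$. Then
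\[
d_1d_2\leq3\area(\Delta)\qquad\text{and}\qquad\#S\leq4d_2.
\]
\end{lemma}
\begin{proof}
Let $V$ be the unit ball of~$d$. By~\eqref{eq:degree}, it is a rotation of the polar body of $\Delta-\Delta$. We use three classical inequalities of plane convex geometry, due to Minkowski, Mahler and Rademacher respectively (see~\cite{GL87,Sch14}):
\[
d_1d_2\area(V)\leq4,\qquad\area(V)\area(\Delta-\Delta)\geq8,\qquad\area(\Delta-\Delta)\leq6\area(\Delta).
\]
Together they give the first claim. Next, let $u,u'\in\Z^2$ be independent vectors realizing the minima. Every $Q\in S$ is a zero or a pole of $z^u$ or $z^{u'}$, because $\nu_Q\neq0$. Hence $\#S\leq2d_1+2d_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main-gonality}]
An irreducible polynomial whose Newton polygon has empty interior has at most two terms and defines a rational curve. As $g\geq1$, Theorem~\ref{thm:main-general} applies to~$F$. The minima $d_1,d_2$ are degrees of nonconstant functions on~$X$, so they are at least~$\gamma$. By Lemma~\ref{lem:minima},
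\[
\hh(F)\geq\frac{d_1d_2}{960\,(2g-2+4d_2)}\geq\frac{\gamma^2}{1920\,(g-1+2\gamma)},
\]
where we used that $t\mapsto t/(g-1+2t)$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-lower}]
Abramovich~\cite{Abr96} proved that the gonality of $X_\Gamma$ satisfies $\gamma\geq\lambda D_\Gamma/24$, where $\lambda$ is any lower bound for the nonzero spectrum of the hyperbolic Laplacian on~$\Gamma\backslash\mathbb H$. For congruence subgroups, one may take $\lambda=975/4096$ by Kim and Sarnak~\cite[Appendix~2]{Kim03}. Thus $\gamma\geq D_\Gamma/101$. The genus formula gives $g-1\leq D_\Gamma/12$. The bound of Corollary~\ref{cor:main-gonality} increases with $\gamma$ and decreases with~$g$, so
\[
\hh(F)\geq\frac{(D_\Gamma/101)^2}{1920\,(D_\Gamma/12+2D_\Gamma/101)}=\frac{D_\Gamma}{2\,020\,000}.\qedhere
\]
\end{proof}

\subsection{Upper bounds from torsion points}
We bound the height of a model through its values at roots of unity. The following is the case $N=2m$, slightly weakened, of an interpolation estimate of Ehrlich and Kieffer~\cite[Corollary~5.4]{EK26}: if $F\in\Qbar[x,y]$ and $m>\deg_xF$ is an integer, then
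\begin{equation}\label{eq:interpolation}
h(F)\leq2\max_{\zeta^{2m}=1}h(F(\zeta,y))+2m\log2+\log m.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main-sharp}]
Write $D=D_\Gamma$, and consider the elliptic curve
\[
E_j:\ Y^2=W^3+3j(1728-j)\,W+2j(1728-j)^2
\]
over $\Qbar(j)$, whose $j$-invariant is~$j$. Let $(T_1,T_2)$ be a basis of $E_j[N]$. The function field of $X(N)$ is generated by $j$ and the abscissas $W(T)$ of the nonzero $N$-torsion points, its Galois group over $\Qbar(j)$ is $\SL_2(\Z/N\Z)/\{\pm1\}$, and the function field of $X_1(N)$ is $\Qbar(j,W(T_1))$; see~\cite[\S7.5]{DS05}.

For $\Gamma=\Gamma_1(N)$, we take $y=W(T_1)$. For $\Gamma=\Gamma(N)$, note that a matrix fixing each of $T_1$, $T_2$ and $T_1+T_2$ up to sign is~$\pm1$. Hence
\[
y=W(T_1)+\varepsilon\,W(T_2)+\varepsilon^2\,W(T_1+T_2)
\]
generates the function field over $\Qbar(j)$ for all but finitely many $\varepsilon\in\Qbar$, and we choose such an $\varepsilon$ among the roots of unity. In both cases, let $F(j,\cdot)$ be the monic minimal polynomial of $y$ over $\Qbar(j)$, which has degree~$D$.

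Division polynomials have constant leading coefficients, so each $W(T)$ is integral over $\Qbar[j]$. Similarly, $W(T)/j$ is integral over $\Qbar[1/j]$, being a torsion abscissa on a twist of $E_j$ with coefficients in that ring. Therefore $F$ is a polynomial of total degree at most~$D$, and it is a plane model of~$X_\Gamma$.

Let $\zeta$ be a root of unity. Then $E_\zeta$ is an elliptic curve whose coefficients are algebraic integers of bounded height. The difference between the canonical height and half the height of the abscissa on $E_\zeta$ is thus bounded by an absolute constant~\cite{Sil90}, so torsion abscissas have bounded height. Each root of $F(\zeta,y)$ is a sum of at most three such abscissas multiplied by roots of unity, and has bounded height as well. Since $F(\zeta,y)$ is monic of degree~$D$, we get $h(F(\zeta,y))=O(D)$. Now~\eqref{eq:interpolation} with $m=D+1$ gives $h(F)=O(D)$, and~\eqref{eq:compare-heights} gives $\hh(F)=O(D)$.

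Finally, both curves have positive genus for $N\geq13$, and we have $D_{\Gamma_1(N)}\asymp N^2$ and $D_{\Gamma(N)}\asymp N^3$. The matching lower bounds follow from Theorem~\ref{thm:main-lower}.
\end{proof}

For $X_1(N)$, the model above has rational coefficients. The order of magnitude $N^2$ is therefore the same whether one allows all algebraic models or only those in~$\Z[x,y]$.

\section{Examples}\label{sec:examples}

We close with three illustrations: the case of modular polynomials, a family showing that Theorem~\ref{thm:main-general} is sharp, and the bound obtained when nothing is known about the genus.

\subsection{Modular polynomials}
Let $N>25$, so that $X_0(N)$ has positive genus. By Theorem~\ref{thm:main-lower} and Cohen's theorem,
\[
\psi(N)\ll\inf_{F\text{ model of }X_0(N)}\hh(F)\ll\psi(N)\log N.
\]
The lower bound also holds for the plane models of $X_\Gamma$ for every congruence subgroup $\Gamma\subseteq\Gamma_0(N)$. Adding level structure and changing invariants, even in a way that depends on~$N$, can therefore reduce the normalized height of $\Phi_N$ by a factor of at most $O(\log N)$. We do not know whether an unbounded gain is possible.

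\subsection{Sharpness of the general inequality}
Let $k,n$ be coprime positive integers, and consider the irreducible polynomial
\[
F=y^k-(x^k+1)^n.
\]
Its Newton polygon has area $k^2n/2$. The curve $X\setminus S$ is an \'etale cover of degree $k^2$ of $\Proj^1\setminus\{0,-1,\infty\}$, so $\chi=k^2$. By Jensen's formula, $\hh(F)=n\cdot m(1+x+y)$, where $m(1+x+y)=0.323\ldots$ Hence
\[
\hh(F)=0.646\ldots\cdot\frac{\area(\Delta)}{\chi}.
\]
Here $\chi$ and $\area(\Delta)/\chi$ can be made large independently of each other, so only the constant in Theorem~\ref{thm:main-general} can be improved.

\subsection{Arbitrary plane curves}
In the setting of Theorem~\ref{thm:main-general}, the genus is at most the number of interior lattice points of~$\Delta$ (Baker's inequality), and $\#S$ is at most the number of lattice points on its boundary. Pick's formula then gives $\chi\leq2\area(\Delta)$, so that
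\[
\hh(F)\geq\frac{1}{640}
\]
for every irreducible $F\in\Qbar[x,y]$ with at least three terms. For plane curves, this is the lower bound of Amoroso and David~\cite{AD03} without its logarithmic factor.

\end{document}
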